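\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Cycles and matchings in random perturbations\\ of arbitrary hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many random edges must be added to an arbitrary $n$-vertex $k$-uniform hypergraph $H$ to create a perfect matching or a loose Hamilton cycle. The threshold is $(n/k)\log(1/q_H)+O(n)$, where $q_H$ is the largest density at which $H$ usually covers a random set of vertices, and the error is $o(n)$ whenever the threshold is superlinear. Thus, beyond a linear number of random edges, the only obstruction is the set of vertices that they miss. For empty $H$ this gives the sharp threshold in Shamir's problem and its analogue for loose cycles, and for dense $H$ it gives a theorem of Krivelevich, Kwan and Sudakov. It also shows that linearly many random edges suffice for nearly regular linear hypergraphs of logarithmic degree. The proof obtains absorbers from the Sauer--Shelah lemma.
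\end{abstract}

\section{Introduction and Results}

A \emph{perfect matching} in a $k$-uniform hypergraph, or \emph{$k$-graph}, is a set of edges that partitions the vertex set. A \emph{loose cycle} is obtained from a graph cycle by enlarging each edge with $k-2$ new vertices of its own. It is a \emph{loose Hamilton cycle} if it contains every vertex. Throughout, $k\ge3$ is fixed, asymptotics are as $n\to\infty$, and we omit inessential roundings. An event holds \emph{a.a.s.}\ if its probability is $1-o(1)$.

Let $\HH_k(n,m)$ be the uniform distribution on $k$-graphs with vertex set $V=[n]$ and $m$ edges. Shamir's problem asks for which $m$ a perfect matching appears. Johansson, Kahn and Vu \cite{JKV} showed that the answer has order $n\log n$, and Kahn \cite{Kahn1,Kahn2} showed that it is the point $(n/k)\log n+O(n)$ at which isolated vertices disappear. For loose Hamilton cycles the order $n\log n$ was established in \cite{Fri,DF,DFLS}, and Frieze and P\'erez-Gim\'enez \cite{FP} proved that $(1+\eps)(n/k)\log n$ edges suffice.

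Bohman, Frieze and Martin \cite{BFM} proposed to add the random edges to a fixed \emph{host}. Krivelevich, Kwan and Sudakov \cite{KKS} brought this model to hypergraphs. They proved that if every $(k-1)$-set of vertices lies in $\Omega(n)$ edges of the host, then $O(n)$ random edges a.a.s.\ create a perfect matching or a loose Hamilton cycle, subject to divisibility. Their hypothesis was later weakened to minimum vertex degree $\Omega(n^{k-1})$ \cite{HZ,CHKMM}, and tighter cycles were treated in \cite{MM,HZ}. For graphs, hosts of sublinear minimum degree have also been studied \cite{HMMMP,MY}.

All these results describe the worst host with a given minimum degree. The underlying question is how much randomness a \emph{given} host needs, and which feature of the host decides this. The expectation threshold theorems \cite{FKNP,PP} apply to every host, but they leave a factor of $\log n$ undetermined, and this factor is the whole difference between an empty host and a dense one. We answer the question for every host that needs more than linearly many random edges, and we characterise the hosts that do not.

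We treat the two structures together. In the \emph{matching case}, $k$ divides $n$ and a \emph{target} is a perfect matching of the complete $k$-graph on $V$. In the \emph{cycle case}, $k-1$ divides $n$ and a target is a loose Hamilton cycle of the complete $k$-graph on $V$. Say that a $k$-graph $H$ \emph{covers} a set $B\subseteq V$ if there is a target in which every edge that meets $B$ belongs to $H$. If $H$ covers $B$, then it covers every subset of $B$. Let $V_q$ contain each vertex independently with probability $q$, and put
\[
\pi_H(q)=\Pr(H\text{ covers }V_q).
\]
If $H\cup R$ contains a target, then $H$ covers the isolated vertices of $R$. When $R$ is random with average degree $\lambda$, these form a random set of density about $e^{-\lambda}$. Our main theorem says that this necessary condition gives the right answer.

\begin{thm}\label{thm:main}
For each $\eps>0$ there is $C=C(k,\eps)$ such that the following holds, in both the matching case and the cycle case. Let $H$ be any $k$-graph on $[n]$, let $R\in\HH_k(n,m)$, and put $\lambda=km/n$. Then:
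\begin{enumerate}
\item[(a)] $\Pr(H\cup R\text{ contains a target})\le\pi_H(e^{-\lambda-\eps})+o(1)$.
\item[(b)] If $\lambda\ge C$, then $\Pr(H\cup R\text{ contains a target})\ge\pi_H(e^{-\lambda+\eps})-o(1)$.
\end{enumerate}
The error terms are uniform in $H$ and $m$.
\end{thm}

For example, the empty host has $\pi_H(q)=(1-q)^n$. So for fixed $x$ and $m=(n/k)(\log n+x)$, the probability of containing a target tends to $\exp(-e^{-x})$. For matchings this is known from \cite{Kahn2}, and for loose cycles it sharpens \cite{FP}. Our proof uses none of the threshold results above. For another example, fix $s\equiv1\pmod k$ and let $H$ consist of $n/s$ disjoint complete $k$-graphs of order $s$. In the matching case $\pi_H(q)=(1-q^s)^{n/s}$, so for $m=(n/ks)(\log n+x)$ the probability tends to $\exp(-e^{-x}/s)$.

In general, let $q_H$ be the largest $q\in[0,1]$ with $\pi_H(q)\ge1/2$, and put $m_H=(n/k)\log(1/q_H)$. Then $m_H$ is the threshold, and the transition has width $O(n)$ for every host.

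\begin{cor}\label{cor:window}
For each $\eps>0$ there is $C=C(k,\eps)$ such that the following holds for large $n$. Let $H$ be any $k$-graph on $[n]$, and let $p(m)$ be the probability in Theorem~\ref{thm:main}.
\begin{enumerate}
\item[(a)] $p(m)\le\eps$ for $m\le m_H-Cn$, and $p(m)\ge1-\eps$ for $m\ge m_H+Cn$.
\item[(b)] If $m_H\ge Cn$, then $p(m)\le1/2+\eps$ for $m\le m_H-\eps n$, and $p(m)\ge1/2-\eps$ for $m\ge m_H+\eps n$.
\end{enumerate}
\end{cor}

Theorem~\ref{thm:main} also says exactly when the conclusion of \cite{KKS} holds. For a sequence of hosts, $O(n)$ random edges a.a.s.\ suffice if and only if $\pi_H(q)\to1$ for some constant $q>0$. This condition is far weaker than density.

\begin{thm}\label{thm:sparse}
For each $K\ge1$ there is $C=C(k,K)$ such that the following holds for all $d=d(n)\ge1$ and $t=t(n)\ge1$. Suppose all vertex degrees of $H$ lie between $d$ and $Kd$, and every pair of vertices lies in at most $d/t$ edges. If $R\in\HH_k(n,m)$ with
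\[
m\ge Cn\left(1+\frac{\log n}{t}\right),
\]
then $H\cup R$ a.a.s.\ contains a target.
\end{thm}

Hosts with minimum degree $\Omega(n^{k-1})$ satisfy the hypothesis with $t=\Omega(n)$. If every pair lies in at most one edge then we may take $t=d$, so linearly many random edges already suffice when the degrees have order $\log n$.

The proof of Theorem~\ref{thm:main} meets two difficulties. The first is that the absorbing method \cite{RRS} normally relies on small subgraphs of a dense host, and neither our host nor a sparse random $k$-graph need contain them. In Section~\ref{sec:absorbers} we obtain absorbers from a count instead. Some vertex set spans exponentially many matchings or cycles, so these shatter a linear set of random edges. This can only happen if a constant fraction of \emph{all} $k$-sets could have served in place of those edges.

The second difficulty is circularity. Once $H$ has covered the vertices that are bad for $R$, the edges it used make other vertices bad. If $H$ is asked to cover those as well, it may do so in a completely different way. We deal with this by a version of McDiarmid's coupling argument \cite{McD}, given in Section~\ref{sec:prelim}. (Ferber \cite{Fer} applied that argument to loose cycles in a different manner.) We combine the two tools in Section~\ref{sec:linear}, finish the proof of Theorem~\ref{thm:main} in Section~\ref{sec:isolated}, and deduce Corollary~\ref{cor:window} and Theorem~\ref{thm:sparse} in Section~\ref{sec:applications}.

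\section{Partial targets and interpolation}\label{sec:prelim}

We begin with the easy half of the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
If $\lambda>1.1\log n$ then $V_{e^{-\lambda-\eps}}$ is a.a.s.\ empty, and there is nothing to prove. Otherwise, draw an infinite sequence of independent uniform vertices and split it into groups of $k$. Discard each group that repeats a vertex or repeats an earlier edge, and let $R$ consist of the first $m$ remaining groups. Each group is discarded with probability $O(1/n)$, so a.a.s.\ $R$ uses only the first $(\lambda+\eps/2)n$ draws.

Let $M$ be an independent Poisson variable with mean $(\lambda+\eps)n$. The vertices missed by the first $M$ draws form a copy of $V_{e^{-\lambda-\eps}}$, and a.a.s.\ they are all isolated in $R$. In that event $H\cup R$ contains a target only if $H$ covers them.
\end{proof}

\begin{rem}
Part (b) fails for small constant $\lambda$. Let $H$ be a perfect matching with one edge deleted, so that $\pi_H(q)=(1-q)^k$ in the matching case. A perfect matching of $H\cup R$ repartitions the union of some $j\ge1$ edges of the original matching into edges of $R$. The expected number of such repartitions is at most
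\[
\sum_{j\ge1}\binom{n/k}{j}\frac{(kj)!}{j!\,k!^j}\left(\frac{m}{\binom nk}\right)^j\le\sum_{j=1}^{n/k}\left(O(\lambda)(j/n)^{k-2}\right)^j,
\]
which is $o(1)$ when $\lambda$ is small enough.
\end{rem}

For part (b) it is convenient to have independent edges. Put $N=\binom{n-1}{k-1}$, and let $\HH(\lambda)$ contain each $k$-set independently with probability $1-e^{-\lambda/N}$. Equivalently, draw a Poisson number of independent uniform $k$-sets, with mean $\lambda n/k$. We call $\lambda$ the \emph{rate}. Rates add under independent unions, and $\HH(\lambda)$ misses a given family of $\theta N$ sets with probability $e^{-\theta\lambda}$. We will often use that, for $v\in V$ and $X\subseteq V$,
\begin{equation}\label{eq:blocked}
\text{at most }k|X|N/n\text{ of the $k$-sets through $v$ meet }X\setminus\{v\}.
\end{equation}

In the cycle case we mark two vertices of each edge that we use as its \emph{joints}, and call the others \emph{inner}. A family of marked edges is a \emph{path system} if no inner vertex of an edge lies in another edge, and the pairs of joints form a simple graph whose components are paths. Its \emph{ends} are the joints that lie in only one edge. A \emph{cycle system} is defined in the same way with cycles in place of paths, so it is a disjoint union of loose cycles.

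A \emph{partial target} is a matching in the matching case, and a path system in the cycle case. It \emph{saturates} all of its vertices other than ends.

\begin{lem}\label{lem:partial}
Let $|B|\le n/(4k)$. If $H$ covers $B$, then $H$ contains a partial target with at most $2|B|$ edges that saturates $B$. Conversely, if $H$ contains a partial target that saturates $B$, then $H$ covers $B$.
\end{lem}

\begin{proof}
For the first statement, take the edges of the target that meet $B$. The converse is clear for matchings. In the cycle case, discard the edges that miss $B$. This leaves $f\le n/(2k)$ edges forming $j\le f$ paths, and we may assume $j\ge1$. Put $g=n/(k-1)-f$, so that $g\ge j$. Joining the paths into one loose cycle with $g$ new edges takes $g(k-1)-j$ new vertices, which is exactly the number of unused vertices.
\end{proof}

Suppose a partial target $F$ does not saturate $v$, and $e$ is an edge through $v$ whose other vertices lie outside $V(F)$. Then we can \emph{extend $F$ at $v$} by adding $e$. In the cycle case we make $v$ a joint of $e$ if it is an end of $F$, and an inner vertex otherwise, which is possible because $k\ge3$. The result is a partial target that saturates $v$ and everything saturated by $F$.

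The next lemma lets us run many greedy procedures on the same randomness. Their failures may be correlated in any way, but the worst case is that they all fail at the same independent set of steps.

Let $I$ be a finite ordered set, and let $(\xi_i)_{i\in I}$ be independent random variables with finite ranges. A \emph{plan} is a procedure with a fixed \emph{demand set} $D\subseteq I$. It goes through the elements $i\in D$ in order, and at step $i$ it passes or fails according to the values of $\xi_j$ for $j\le i$. It \emph{succeeds} if it passes every step.

\begin{lem}\label{lem:interpolation}
Consider a finite family of plans, and let $\varphi_i\in[0,1]$ for $i\in I$. Suppose that, given any values of $(\xi_j)_{j<i}$ for which a plan reaches step $i$, that plan fails there with probability at most $\varphi_i$. Let $B$ contain each $i\in I$ independently with probability $\varphi_i$. Then
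\[
\Pr(\text{some plan succeeds})\ge\Pr(\text{some plan has a demand set disjoint from }B).
\]
\end{lem}

\begin{proof}
Take $I=[r]$, and take $B$ independent of the $\xi_i$. Let $E_i$ be the event that some plan passes all its steps $j\le i$ and demands no element of $B\setminus[i]$. The two sides of the inequality are $\Pr(E_r)$ and $\Pr(E_0)$, so it is enough to show that $\Pr(E_i)\ge\Pr(E_{i-1})$.

Condition on $\xi_1,\dots,\xi_{i-1}$ and on $B\setminus[i]$. Consider the plans that pass all their steps $j<i$ and demand no element of $B\setminus[i]$. If there are none, then neither event holds. If one of them does not demand $i$, then both events hold. Otherwise $E_{i-1}$ holds exactly when $i\notin B$, which has probability $1-\varphi_i$. On the other hand, $E_i$ holds whenever a fixed one of these plans passes step $i$, which has probability at least $1-\varphi_i$.
\end{proof}

\section{Absorbers from shattered sets}\label{sec:absorbers}

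By a \emph{tuple} we mean an ordered $k$-tuple of distinct vertices. We regard it as an edge, whose joints in the cycle case are its first two entries. A \emph{sample} is a uniformly random tuple, and samples are always independent. A collection of tuples is a \emph{piece} if it forms a matching, in the matching case, or a single loose cycle with the given joints, in the cycle case.

We first find large pieces everywhere. For cycles we use the depth-first search argument of Ben-Eliezer, Krivelevich and Sudakov \cite{BKS}.

\begin{lem}\label{lem:pieces}
For each $\gamma>0$ there is $C$ such that a sequence of $Cn$ samples a.a.s.\ has the following property. Every set $W$ of at least $\gamma n$ vertices contains a piece made of at least $\gamma n/(4k)$ samples.
\end{lem}

\begin{proof}
Put $\eta=\gamma/(20k)$. With probability at least $1-(k+1)^n(1-\eta^k)^{Cn}$, there is a sample in $X_1\times\dots\times X_k$ for all disjoint sets $X_1,\dots,X_k$ of size at least $\eta n$. For large $C$ this holds a.a.s., and we assume it. A maximal matching in $W$ then misses fewer than $k\eta n$ vertices of $W$, which settles the matching case.

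For the cycle case, fix $J\subseteq W$ of size $\gamma n/(2k)$. We maintain a partition of $J$ into a stack, a set $S$ of finished vertices and a set $T$ of unvisited vertices, together with a set $Y$ of unused vertices. Initially $T=J$ and $Y=W\setminus J$. If the stack is empty, move a vertex of $T$ onto it. Otherwise let $x$ be its top vertex. If there is a sample in $\{x\}\times T\times Y^{k-2}$, move its second entry onto the stack and delete its inner vertices from $Y$. If there is none, move $x$ to $S$.

The stack always lists the joints of a loose path, we always have $|Y|\ge\gamma n/2$, and there is never a sample in $S\times T\times Y^{k-2}$. At some moment $|S|=|T|$, and then both sets have fewer than $\eta n$ vertices. Take a sample with one joint among the first $\eta n$ vertices of the stack, the other among the last $\eta n$, and its inner vertices in $Y$. It closes a loose cycle with at least $|J|-4\eta n\ge\gamma n/(4k)$ edges.
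\end{proof}

Let $\Gamma$ be a sequence of samples. A set $A\subseteq V$ is a \emph{$c$-absorber} for $\Gamma$ if there is a family $\T$ of sequences of distinct vertices of $A$, containing the empty sequence, with the following properties.
\begin{enumerate}
\item[(A1)] Every sequence in $\T$ of length less than $cn$ has at least $cn$ one-term extensions in $\T$.
\item[(A2)] Suppose a sequence in $\T$ has length divisible by $k$, and cut it into consecutive tuples, which we call its \emph{virtual edges}. Then these, together with some samples from $\Gamma$, form a piece with vertex set exactly $A$.
\end{enumerate}
The virtual edges need not belong to $\Gamma$. In the matching case, the definition says that we may remove vertices from $A$ one at a time, always with linearly many choices, and what remains has a perfect matching whenever its size is divisible by $k$.

\begin{lem}\label{lem:absorber}
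There are $c\in(0,1/10]$ and $C$, depending only on $k$, such that for a sequence of $Cn$ samples, a.a.s.\ every set of at least $n/10$ vertices contains a $c$-absorber.
\end{lem}

We use the Sauer--Shelah lemma \cite{Sau,She}: a family of more than $\sum_{i<s}\binom mi$ subsets of $[m]$ \emph{shatters} some set $X$ of size $s$, meaning that every subset of $X$ is the intersection of $X$ with a member of the family. The rank argument below is in the spirit of Littlestone's mistake bound for online learning \cite{Lit}.

\begin{proof}[Proof of Lemma~\ref{lem:absorber}]
We first find many pieces with a common vertex set. Let $C_1$ be given by Lemma~\ref{lem:pieces} for $\gamma=1/10$, let $L=2^{120k}$, and take samples $e_1,\dots,e_m$ with $m=LC_1n$. We identify a piece made of samples with its set of indices. By Markov's inequality, a.a.s.\ at least half of the subsets of $[m]$ of size $C_1n$ satisfy the conclusion of Lemma~\ref{lem:pieces}. A given set of at least $n/(40k)$ indices lies in at most an $L^{-n/(40k)}=8^{-n}$ fraction of the subsets of that size. So every set $W$ of at least $n/10$ vertices contains at least $8^n/2$ pieces, and at least $2^n$ of them have the same vertex set $A\subseteq W$.

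Choose a constant $\delta>0$ so small that $t=\delta n$ satisfies $\sum_{i<2t}\binom mi<2^n$. Then the pieces with vertex set $A$ shatter some $X\subseteq[m]$ of size $2t$. It remains to show that a.a.s.\ every set $A$ with this property is an absorber.

Fix $A\subseteq V$ and $X\subseteq[m]$ with $|X|=2t$, and expose the samples with indices outside $X$. Call a sequence $S$ of tuples \emph{completable} if its terms, together with some exposed samples, list the edges of a piece with vertex set $A$ once each. Let $\theta>0$ be a small constant. We define a rank $r(S)$ by downward induction on the length of $S$, noting that completable sequences have length at most $n$. If $S$ is not completable, put $r(S)=-1$. Otherwise let $r(S)$ be the largest $r\ge1$ such that at least $\theta n^k$ tuples $e$ satisfy $r(S,e)\ge r-1$, or $0$ if there is no such $r$. By maximality, if $S$ is completable and $e$ is a new sample, then
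\begin{equation}\label{eq:skip}
\Pr\big(r(S,e)\ge r(S)\big)\le2\theta.
\end{equation}

Now start with $S$ empty and expose the samples $e_i$ with $i\in X$ one by one. If $r(S,e_i)<r(S)$, append $e_i$ to $S$, and otherwise skip it. Stop if $S$ is not completable. Suppose that the pieces with vertex set $A$ shatter $X$. Then every subsequence of $(e_i)_{i\in X}$ is completable, so we never stop early and we append at most $r(\emptyset)$ samples. If also $r(\emptyset)<t$, then we skip at least $t$ samples. By \eqref{eq:skip}, the probability of at least $t$ skips is at most $2^{2t}(2\theta)^t=(8\theta)^{\delta n}$.

There are at most $2^{n+m}$ choices for $(A,X)$. So if $\theta$ is small enough, then a.a.s.\ $r(\emptyset)\ge t$ for every pair $(A,X)$ such that the pieces with vertex set $A$ shatter $X$.

Finally we show that $r(\emptyset)\ge t$ makes $A$ a $c$-absorber, with $c=\min\{\delta,2^{-k-1}\theta,1/10\}$. If $S$ consists of $j<t$ tuples, call a tuple $e$ \emph{good for $S$} if all entries of $(S,e)$ are distinct and $r(S,e)\ge t-j-1$. Let $\T$ consist of the empty sequence and all sequences $(S,y)$ where $S$ is as above, $y$ has $i$ entries with $1\le i\le k$, and
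\begin{equation}\label{eq:tree}
y\text{ is an initial segment of at least }2^{-i-1}\theta n^{k-i}\text{ tuples that are good for }S.
\end{equation}
A member of $\T$ of length $jk$ has distinct entries and rank at least $t-j\ge0$, which gives (A2).

Suppose such a member $S$ has length less than $cn$. Then at least $\theta n^k$ tuples $e$ have $r(S,e)\ge t-j-1$, and at most $kcn^k\le\theta n^k/2$ tuples meet $S$. So \eqref{eq:tree} also holds for $i=0$. By averaging, if $y$ has $i<k$ entries and begins at least $\sigma n^{k-i}$ good tuples, then at least $\sigma n/2$ one-term extensions of $y$ each begin at least $\sigma n^{k-i-1}/2$ good tuples. This gives (A1).
\end{proof}

\section{Finishing with linearly many random edges}\label{sec:linear}

Fix $c$ from Lemma~\ref{lem:absorber}, and put $\rho=c/(10k^2)$. In this section we show that linearly many random edges suffice for any host that covers a random set of density $\rho$. For later use we allow a small set $P$ that the random edges must avoid. We write $G-P$ for the set of edges of $G$ that miss $P$.

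\begin{lem}\label{lem:finish}
There is $C_0=C_0(k)$ such that for every $k$-graph $H$ and every $P\subseteq V$ with $|P|\le\rho n$,
\[
\Pr\big(H\cup(\HH(C_0)-P)\text{ contains a target}\big)\ge\Pr(H\text{ covers }P\cup V_\rho)-o(1),
\]
uniformly in $H$ and $P$.
\end{lem}

Choose a constant $\mu$ with $k\exp(-\mu c^{k-1})\le\rho/2$. A \emph{bundle} at a vertex $v$ contains each $k$-set through $v$ independently with probability $1-e^{-\mu/N}$. If we take $j$ independent bundles at every vertex, their union is $\HH(jk\mu)$. So, by taking $C_0$ large, we can arrange that $\HH(C_0)$ a.a.s.\ contains a sequence $\Gamma$ of any prescribed linear number of samples and any prescribed constant number of bundles at each vertex, all of them independent. Let $C'n$ samples be enough both for Lemma~\ref{lem:absorber} and for Lemma~\ref{lem:pieces} with $\gamma=\rho$.

When we use an absorber $A$, we keep a current sequence in its family $\T$, which is initially empty. To \emph{attach} a vertex $v\notin A$ using a bundle at $v$ is to extend the current sequence within $\T$ by a block $T$ of $k-1$ entries such that $\{v\}\cup T$ is in the bundle. While the sequence is shorter than $cn-k$, property (A1) offers at least $(cn)^{k-1}/(k-1)!\ge c^{k-1}N$ suitable $k$-sets. So an attempt with a new bundle fails with probability at most $\rho/(2k)$. All arbitrary choices within a plan are made by a fixed rule.

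\begin{proof}[Proof of Lemma~\ref{lem:finish} in the matching case]
Let $\Gamma$ consist of $C'n$ samples, and condition on an outcome that satisfies Lemmas~\ref{lem:pieces} and~\ref{lem:absorber}. Let $\xi_v$ be a bundle at $v$.

We make a plan for each matching $F\subseteq H$ with at most $6\rho n$ edges that saturates $P$. Choose an absorber $A$ disjoint from $V(F)$, and a maximal matching $M$ of samples in $V\setminus(V(F)\cup A)$. The set $U$ of remaining vertices has size less than $\rho n$, and this is the demand set. The plan is to attach the vertices of $U$ in order.

By (A2) for the empty sequence, $k$ divides $|A|$, and hence $k$ divides $|U|$. So if the plan succeeds, the final sequence has length divisible by $k$. By (A2), the vertices of $A$ outside this sequence have a perfect matching in $\Gamma$. Together with $F$, $M$ and the attaching edges, it forms a perfect matching of $V$ in which only edges of $F$ meet $P$.

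Let $B=V_\rho$. A.a.s.\ $|P\cup B|\le3\rho n$. If in addition $H$ covers $P\cup B$, then Lemma~\ref{lem:partial} gives a plan with $U\cap B=\emptyset$. The result follows from Lemma~\ref{lem:interpolation} with every $\varphi_v=\rho$.
\end{proof}

The cycle case needs one more idea. The two ends of a path should be attached consecutively, but Lemma~\ref{lem:interpolation} requires one order for all plans, and different plans pair their ends differently. We therefore work in two stages. First we close the paths into cycles, with no control over connectivity. Each of these cycles contains a sample. We then open each cycle at such a sample, so that its two ends belong to a single element of a list that is the same for all plans.

\begin{proof}[Proof of Lemma~\ref{lem:finish} in the cycle case]
Let $\Gamma$ consist of $2C'n$ samples, and put $\Delta=\lceil2C'k/\rho\rceil$. Call a vertex \emph{light} if it lies in at most $\Delta$ samples, and call a sample light if all its vertices are. All but at most $\rho n$ vertices are light. At each vertex take one bundle for the first stage and $\Delta+2$ bundles for the second. Let $G$ be the union of the bundles of the first stage.

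A \emph{layout} consists of the following objects:
\begin{itemize}
\item a cycle system in $H\cup((\Gamma\cup G)-P)$ that contains $P$ and has at most $7\rho n$ cycles;
\item in each cycle, an edge called its \emph{handle}, which is a light sample that misses $P$;
\item a $c$-absorber $A'$ for $\Gamma$, disjoint from the cycles, such that the set $U$ of vertices in neither $A'$ nor a cycle has size at most $2\rho n$.
\end{itemize}
For fixed $H$ and $P$, the set of layouts depends only on $\Gamma$ and $G$. Independently of everything else, let $B_1$ and $B_2$ be independent copies of $V_{\rho/2}$, and let $J$ contain each sample of $\Gamma$ independently with probability $\rho/2$.

\medskip\noindent\textbf{Claim:} with probability at least $\Pr(H\text{ covers }P\cup V_\rho)-o(1)$, there is a layout with no handle in $J$ and with $U\cap B_2=\emptyset$.
\medskip

The sequence $\Gamma'=\Gamma\setminus J$ a.a.s.\ has at least $C'n$ terms, so it a.a.s.\ satisfies Lemmas~\ref{lem:pieces} and~\ref{lem:absorber}. Condition on such $\Gamma$ and $J$, and on $B_2$. Let $\xi_v$ be the first-stage bundle at $v$.

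We make a plan for each path system $F\subseteq H$ with at most $6\rho n$ edges that saturates $P\cup B_2$. Its demand set is the set of ends of $F$. Choose a set $W$ of $n/10$ light vertices outside $V(F)$, and an absorber $A\subseteq W$ for $\Gamma'$. At an end $v$, look in $\xi_v$ for an edge consisting of $v$, a vertex $x$ that extends the current sequence, and $k-2$ vertices that lie outside $V(F)\cup W$ and outside the edges chosen so far. Give this edge the joints $v$ and $x$, and append $x$ to the sequence. After every second end, extend the sequence within $\T$ by $k-2$ arbitrary entries. In this way the vertices $x$ are exactly the joints of the virtual edges. The sequence has length at most $6k\rho n<cn$, and there are always at least $c^{k-1}N$ suitable edges. So each step fails with probability at most $\rho/2$.

Suppose that the plan succeeds. Take the loose cycle on $A$ given by (A2), delete its virtual edges, and add $F$ and the chosen edges. Every joint now lies in two edges, so we have a cycle system. It contains $V(F)$, it has at most $6\rho n$ cycles and at most $n/2$ vertices, and only edges of $F$ meet $P$. The virtual edges were pairwise disjoint, so every cycle contains a sample of $\Gamma'$ inside $A$, which we take as its handle.

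Choose an absorber $A'$ among the remaining vertices. Then, as long as at least $\rho n$ light vertices remain, use Lemma~\ref{lem:pieces} to find a further cycle of $\Gamma'$ among them, and take any of its edges as its handle. This adds at most $4k/\rho$ cycles and leaves at most $2\rho n$ vertices. Since $B_2\subseteq V(F)$, we obtain a layout as in the claim.

A.a.s.\ $|P\cup B_1\cup B_2|\le3\rho n$. If in addition $H$ covers this set, then by Lemma~\ref{lem:partial} some plan has no end in $B_1$. As $B_1\cup B_2$ is a copy of $V_q$ with $q\le\rho$, the claim follows from Lemma~\ref{lem:interpolation}.

\medskip
For the second stage, condition only on $\Gamma$ and $G$. Let $I$ list the light samples, followed by the vertices. For a light sample $e$, let $\xi_e$ consist of one bundle at each of its $k$ vertices. For a vertex $v$, let $\xi_v$ consist of two bundles at $v$. We have enough second-stage bundles to make these variables independent.

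We make a plan for each layout, whose demand set consists of its handles and the vertices of $U$. The order of a loose cycle is divisible by $k-1$, and $A'$ spans a loose cycle, so $k-1$ divides $|U|$. Form a list of \emph{requests} $(v_1,\dots,v_k)$ as follows. Each handle gives a request, consisting of its inner vertices followed by its two joints. Then cut $U$, in order, into groups $u_1,\dots,u_{k-1}$, and let each group give the request $(u_1,\dots,u_{k-2},u_{k-1},u_{k-1})$. The plan is to attach the entries of all requests to $A'$ in order, each with its own bundle. The sequence reaches length at most $9k^2\rho n=0.9cn$. Each step of the plan makes at most $k$ attachments, so it fails with probability at most $\rho/2$.

By Lemma~\ref{lem:interpolation} and the claim, some plan succeeds with probability at least $\Pr(H\text{ covers }P\cup V_\rho)-o(1)$. It remains to check that success gives a loose Hamilton cycle.

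Take the loose cycle on $A'$ given by (A2) for the final sequence. A request $(v_1,\dots,v_k)$ accounts for $k(k-1)$ consecutive entries of this sequence. They form $k$ blocks $T_1,\dots,T_k$, and also $k-1$ virtual edges $f_1,\dots,f_{k-1}$. The joints of $f_i$ occupy positions $(i-1)k+1$ and $(i-1)k+2$. So both lie in $T_i$ when $i\le k-2$, while the joints $x,x'$ of $f_{k-1}$ are the last entry of $T_{k-1}$ and the first entry of $T_k$.

For $i\le k-2$, replace $f_i$ by the edge $\{v_i\}\cup T_i$ with the same joints. Replace $f_{k-1}$ by the edge $\{v_{k-1}\}\cup T_{k-1}$ with joints $x,v_{k-1}$ and the edge $\{v_k\}\cup T_k$ with joints $v_k,x'$. If the request came from $U$, then $v_{k-1}=v_k$. If it came from a handle, join $v_{k-1}$ to $v_k$ by the cycle of that handle with the handle deleted. After doing this for every request, the pairs of joints form a single cycle, and every other vertex of $V$ lies in exactly one edge. So we have a loose Hamilton cycle, and none of the attaching edges meets $P$.
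\end{proof}

\section{Reducing to the isolated vertices}\label{sec:isolated}

We now prove Theorem~\ref{thm:main}(b). It is enough to show, for each fixed $\eps\in(0,1)$ and large $C$, that
\begin{equation}\label{eq:goal}
\Pr\big(H\cup\HH(\lambda)\text{ contains a target}\big)\ge\pi_H\big((1+3\eps)e^{-\lambda}\big)-o(1)
\qquad\text{for }C\le\lambda\le1.1\log n.
\end{equation}
Indeed, in the notation of the theorem put $\lambda'=\min\{\lambda-\eps/2,\,1.1\log n\}$. Then $\HH(\lambda')$ a.a.s.\ has at most $m$ edges, so it can be coupled to lie a.a.s.\ inside $R$. Apply \eqref{eq:goal} to $\lambda'$, with $\eps$ replaced by some $\eps'$ satisfying $1+3\eps'\le e^{\eps/2}$. If $\lambda'=\lambda-\eps/2$ this gives the required bound, and if $\lambda'=1.1\log n$ it gives $1-o(1)$.

We cannot simply reserve a copy of $\HH(C_0)$ for Lemma~\ref{lem:finish}, since this would multiply the number of isolated vertices by $e^{C_0}$. Instead we first identify a small set of vertices that are in danger of being isolated, and we reserve no edges at those vertices. Write $\HH(\lambda)=R_1\cup R_2\cup R_3$, where the three parts are independent with rates $\lambda/4$, $3\lambda/4-C_0$ and $C_0$. Let $P$ be the set of isolated vertices of $R_1$. Any two vertices are both isolated with probability $(1+o(1))e^{-\lambda/2}$, so by Chebyshev's inequality a.a.s.\ $|P|\le2e^{-\lambda/4}n\le\rho n$. Put
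\[
q_1=e^{-3\lambda/5},\qquad q_2=(1+\eps)e^{-3\lambda/4}\le q_1.
\]
Given $R_1$, let $B$ contain each vertex of $P$ with probability $q_2$, and each other vertex with probability $q_1$, independently.

\begin{lem}\label{lem:first}
$\Pr(H\cup R_1\text{ covers }B)\ge\pi_H\big((1+3\eps)e^{-\lambda}\big)-o(1)$, and a.a.s.\ $|B|\le2q_1n$.
\end{lem}

\begin{proof}
Let $Q=V_{q_1}$, and give each vertex a coin that shows heads with probability $q_2/q_1$, all independently of $R_1$. We may take $B$ to be the set of vertices of $Q$ that are not in $P$ or whose coin shows heads. Since $q_1n\ge n^{1/3}$, a.a.s.\ $|B|\le|Q|\le2q_1n$.

Condition on such a set $Q$, and on the edges of $R_1$ with at least two vertices in $Q$. Let $Z$ be the set of vertices of $Q$ in these edges. For $v\in Q\setminus Z$, let $\xi_v$ consist of the coin of $v$ and the edges of $R_1$ that meet $Q$ exactly in $v$. These variables are independent, and $\xi_v$ determines whether $v\in B$.

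We make a plan for each partial target $F\subseteq H$ with at most $2|Q|$ edges that saturates $Z$. Its demand set is the set of unsaturated vertices of $Q$. At step $v$, do nothing if $v\notin B$. Otherwise extend the current partial target at $v$ by an edge from $\xi_v$, and fail if this is impossible. By Lemma~\ref{lem:partial}, success implies that $H\cup R_1$ covers $B$.

At each step, $Q$ and the current partial target have at most $4k|Q|$ vertices in total. By \eqref{eq:blocked}, at most $\beta N$ of the $k$-sets through $v$ are unsuitable, where $\beta=8k^2q_1$. Failure requires two independent events: no suitable edge is present, and either the coin shows heads or some unsuitable edge is present. So it has probability at most
\[
\varphi=e^{-(1-\beta)\lambda/4}\left(\frac{q_2}{q_1}+\frac{\beta\lambda}4\right).
\]
For large $C$ we have
\[
q_1\varphi=e^{\beta\lambda/4}\left((1+\eps)e^{-\lambda}+2k^2\lambda e^{-29\lambda/20}\right)\le(1+2\eps)e^{-\lambda}.
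\]
Let $Q'$ contain each vertex of $Q$ independently with probability $\varphi$, so that unconditionally $Q'$ is a copy of $V_{q_1\varphi}$. Lemmas~\ref{lem:partial} and~\ref{lem:interpolation} give
\[
\Pr(H\cup R_1\text{ covers }B)\ge\Pr(H\text{ covers }Z\cup Q')-o(1).
\]

To dispose of $Z$, let $Y$ be an independent copy of $V_{\eps e^{-\lambda}}$. We show that a.a.s.\ $|Z|\le|Y\setminus Q|$. Given $Q$ as above, $|Z|/k$ is stochastically dominated by a Poisson variable with mean $k\lambda q_1^2n=k\lambda e^{-6\lambda/5}n$. If $\lambda\ge0.9\log n$, this mean is $o(1)$. Otherwise $|Y\setminus Q|$ is binomial with mean $M\ge\eps e^{-\lambda}n/2$, which tends to infinity. For large $C$ we have $k^2\lambda e^{-6\lambda/5}n\le M/4$, so by Chebyshev's inequality a.a.s.\ $|Z|\le M/2\le|Y\setminus Q|$.

Let $g(j)$ be the probability that $H$ covers a uniformly random $j$-set. This is a non-increasing function of $j$. The distributions of $Z\cup Q'$ and $Y\cup Q'$ are invariant under permutations of $V$, so
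\[
\Pr(H\text{ covers }Z\cup Q')=\E\,g(|Z\cup Q'|)\ge\E\,g(|Y\cup Q'|)-o(1)\ge\pi_H\big((1+3\eps)e^{-\lambda}\big)-o(1).\qedhere
\]
\end{proof}

Let $H'$ consist of $H\cup R_1\cup R_2$ and those edges of $R_3$ that meet $P$.

\begin{lem}\label{lem:second}
Let $X$ be a copy of $V_\rho$, independent of everything else. Then
\[
\Pr(H'\text{ covers }P\cup X)\ge\Pr(H\cup R_1\text{ covers }B)-o(1).
\]
\end{lem}

\begin{proof}
Condition on $R_1$ and $X$, with $|P|\le2e^{-\lambda/4}n$ and $|X|\le2\rho n$. Let $I$ list $P$, followed by $X\setminus P$. For $v\in P$, let $\xi_v$ be the set of edges of $R_2\cup R_3$ that meet $P$ exactly in $v$. For $v\in X\setminus P$, let $\xi_v$ be the set of edges of $R_2$ that meet $P\cup X$ exactly in $v$. These variables concern disjoint families of $k$-sets, so they are independent.

We make a plan for each partial target $F\subseteq H\cup R_1$ with at most $4q_1n$ edges. Its demand set is the set of unsaturated vertices of $P\cup X$. At step $v$, do nothing if $v$ has become saturated. Otherwise extend the current partial target at $v$ by an edge from $\xi_v$, and fail if this is impossible. By Lemma~\ref{lem:partial}, success implies that $H'$ covers $P\cup X$.

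If $v\in P$, the current partial target has at most $6e^{-\lambda/4}n$ edges, so there are at most $8ke^{-\lambda/4}n$ vertices to avoid. By \eqref{eq:blocked}, for large $C$ the step fails with probability at most
\[
\exp\left(-\tfrac{3\lambda}4\big(1-8k^2e^{-\lambda/4}\big)\right)\le q_2.
\]
If $v\in X\setminus P$, the current partial target has at most $3\rho n$ edges, so there are at most $4k\rho n$ vertices to avoid. Since $4k^2\rho\le1/25$, for large $C$ the step fails with probability at most
\[
\exp\left(-\tfrac{24}{25}\big(\tfrac{3\lambda}4-C_0\big)\right)\le q_1.
\]
We may therefore take the random set in Lemma~\ref{lem:interpolation} to be $B\cap I$. If $|B|\le2q_1n$ and $H\cup R_1$ covers $B$, then by Lemma~\ref{lem:partial} some plan has a demand set disjoint from $B$. The result follows.
\end{proof}

Finally, condition on $R_1$, on $R_2$, and on the edges of $R_3$ that meet $P$. This determines $H'$ and $P$, and leaves $R_3-P$ distributed as $\HH(C_0)-P$. Since $H'\cup(R_3-P)=H\cup\HH(\lambda)$, Lemma~\ref{lem:finish} gives
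\[
\Pr\big(H\cup\HH(\lambda)\text{ contains a target}\big)\ge\Pr(H'\text{ covers }P\cup X)-o(1).
\]
Together with Lemmas~\ref{lem:first} and~\ref{lem:second}, this proves \eqref{eq:goal} and completes the proof of Theorem~\ref{thm:main}.

\section{Thresholds and sparse hosts}\label{sec:applications}

The width of the transition is bounded by the argument of Bollob\'as and Thomason \cite{BT}, applied to vertices rather than edges.

\begin{proof}[Proof of Corollary~\ref{cor:window}]
Part (b) is immediate from Theorem~\ref{thm:main} and the definition of $q_H$. For (a), let $j$ be a positive integer with $jq\le1$. The set $V_{jq}$ can be coupled to contain $j$ independent copies of $V_q$, so $\pi_H(jq)\le\pi_H(q)^j$. Choose $j\ge2$ with $2^{-j}\le\eps/2$ and $2^{-1/j}\ge1-\eps/2$, and let $C$ be large.

If $m\ge m_H+Cn$, then $e^{-\lambda+1}\le q_H/j$, and $\pi_H(q_H/j)\ge2^{-1/j}$. If $m\le m_H-Cn$, then $jq_H\le e^{-\lambda-1}<1$. In this case $\pi_H(q_H)=1/2$ by continuity, so $\pi_H(jq_H)\le2^{-j}$. In both cases we conclude by Theorem~\ref{thm:main}, with $1$ in place of $\eps$.
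\end{proof}

Before proving Theorem~\ref{thm:sparse}, we note that both terms in its bound are needed when $K$ is large in terms of $k$. The unbalanced complete bipartite hypergraphs of \cite{KKS} require $\Omega(n)$ random edges. For $t\le\log n$, choose $s$ not divisible by $k$ and about a large constant times $t$. Let $H$ be a disjoint union of complete $k$-graphs with orders between $s$ and $2s$, of which at least $n/(2s)$ have order $s$. Then $H$ satisfies the hypothesis, but it covers no set containing a component of order $s$. So $\pi_H(n^{-1/(2s)})\le(1-n^{-1/2})^{n/(2s)}=o(1)$, and by Theorem~\ref{thm:main}(a) we need $\lambda\ge(\log n)/(2s)-1$.

We use a theorem of Haxell \cite{Hax}: if the vertices of a graph with maximum degree $\Delta$ are partitioned into nonempty classes of size at least $2\Delta$, then there is an independent set with one vertex from each class.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
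Put
\[
\eta=\frac1{4k},\qquad q=\frac{\eta}{ekK}\,n^{-2/(\eta t)}.
\]
Then $\log(1/q)=O(1+(\log n)/t)$, so by Theorem~\ref{thm:main}(b) it is enough to show that $H$ a.a.s.\ covers $B=V_q$.

Let $d(v,w)$ be the number of edges containing both $v$ and $w$, and put $L_w=\sum_{v\in B\setminus\{w\}}d(v,w)$. The variable $tL_w/d$ is a sum of independent variables with values in $[0,1]$, and its mean is at most $kKqt$. By the Chernoff bound,
\[
\Pr(L_w\ge\eta d)\le(ekKq/\eta)^{\eta t}=n^{-2}.
\]
So a.a.s.\ $L_w<\eta d$ for every vertex $w$, and a.a.s.\ $|B|\le n/(4k)$. Assume that both hold.

For $v\in B$, let $E_v$ be the set of edges of $H$ that meet $B$ exactly in $v$. Then $|E_v|\ge d-L_v>d/2$. An edge $f\in E_v$ intersects at most $\sum_{w\in f\setminus\{v\}}L_w<d/4$ edges from the other classes. By Haxell's theorem there is a matching with one edge from each $E_v$. In the cycle case we choose the joints of its edges outside $B$. In either case we have a partial target that saturates $B$, so $H$ covers $B$ by Lemma~\ref{lem:partial}.
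\end{proof}

\section{Concluding Remarks}

We have shown that, beyond a linear number of random edges, perfect matchings and loose Hamilton cycles in a randomly perturbed $k$-graph are governed by the ability of the host to cover a random set of vertices. Several questions remain.

For hosts that need at most $Cn$ random edges, Theorem~\ref{thm:main} does not determine the order of the threshold. The remark in Section~\ref{sec:prelim} shows that isolated vertices are then not the only obstruction, and it would be interesting to know what the others are.

Our results also do not extend directly to tighter cycles. Their thresholds in random hypergraphs are much larger than $n\log n$, so a criterion for arbitrary hosts would have to take a different form.

Finally, the proof of Lemma~\ref{lem:absorber} gives very large constants and no efficient way to find an absorber. We do not know whether the targets in Theorem~\ref{thm:sparse} can be found in polynomial time when $t\ge\log n$.

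\end{document}
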